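\documentclass[reqno,12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}

\renewcommand{\tilde}{\widetilde}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\CC}{{\mathbb C}}
\DeclareMathOperator{\hol}{Hol}

\begin{document}

\title[The Dixon--Esterle problem]{The Dixon--Esterle problem in dimension two}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
In 1986, Dixon and Esterle asked whether there exist entire maps $F_n:\CC^p\to\CC^p$ such that
$$
\bigcap_{n\ge1}F_1\circ\dots\circ F_n(\CC^p)=\emptyset.
$$
For $p=1$, this is ruled out by Picard's theorem. We prove that it is also impossible for $p=2$. In particular, every decreasing sequence of Fatou--Bieberbach domains in $\CC^2$ has non-empty intersection. The proof rests on a rigidity theorem: if $F,G$ are non-degenerate entire self-maps of $\CC^2$, then every component of $\CC^2\setminus\overline{G(\CC^2)}$ is also a component of $\CC^2\setminus\overline{G\circ F(\CC^2)}$.
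\end{abstract}

\maketitle

\section{Introduction}

Let $F_1,F_2,\dots$ be entire maps from $\CC^p$ to itself. The ranges of their successive compositions form a decreasing sequence of sets. Dixon and Esterle \cite{DE86} asked whether the maps can be chosen so that
\begin{equation}\label{E:DE}
\bigcap_{n\ge1}F_1\circ\dots\circ F_n(\CC^p)=\emptyset.
\end{equation}
They showed that one such sequence, in any dimension, would force all characters on commutative Fr\'echet algebras to be continuous, and so would solve the problem of Michael \cite{Mi52}. This approach is developed further in \cite{Es96} and surveyed in \cite{Es12}. (A solution of Michael's problem by other means is announced in \cite{Pa26}. As the implication runs in one direction only, this has no bearing on \eqref{E:DE}.)

If $p=1$, then \eqref{E:DE} cannot hold, because a non-constant entire function omits at most one value. This argument breaks down for $p=2$, owing to the existence of \emph{Fatou--Bieberbach domains}, namely proper subdomains of $\CC^2$ biholomorphic to $\CC^2$. Such a domain can omit any given ball, and there are now very flexible methods for constructing them, see \cite{DE86,RR88,Wo05} and the survey \cite{FK21}. It is thus natural to look for a decreasing sequence of Fatou--Bieberbach domains with empty intersection, which amounts to \eqref{E:DE} with injective maps. To our knowledge, the question has remained open for every $p\ge2$, with or without injectivity. The purpose of this paper is to answer it for $p=2$.

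We need some terminology. A \emph{surface} is a connected complex manifold of dimension two. A holomorphic map between surfaces is \emph{non-degenerate} if it has a \emph{regular point}, that is, a point where its differential is invertible. A connected complex manifold is \emph{Liouville} if every plurisubharmonic function on it that is bounded above is constant. Thus $\CC^2$, and with it every Fatou--Bieberbach domain, is a Stein Liouville surface.

\begin{theorem}\label{T:main}
\leavevmode
\begin{enumerate}[\upshape(i)]
\item For every sequence of entire maps $F_n:\CC^2\to\CC^2$, we have
\begin{equation}\label{E:main}
\bigcap_{n\ge1}F_1\circ\dots\circ F_n(\CC^2)\ne\emptyset.
\end{equation}
If all the $F_n$ are non-degenerate, then this intersection is uncountable and unbounded, and it is dense in $\bigcap_{n}\overline{F_1\circ\dots\circ F_n(\CC^2)}$.
\item Every decreasing sequence of pseudoconvex Liouville domains in $\CC^2$ has non-empty intersection. In particular, this is true of Fatou--Bieberbach domains.
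\end{enumerate}
\end{theorem}

The role of Picard's theorem is taken over by our second result. Let us call the components of $\CC^2\setminus\overline{E}$ the \emph{holes} of a set $E\subset\CC^2$. Composing with a further map may create new holes in the range, but it turns out that it can never enlarge an existing one.

\begin{theorem}\label{T:rigid}
Let $X,Y$ be Stein Liouville surfaces, and let $F:Y\to X$ and $G:X\to\CC^2$ be non-degenerate holomorphic maps.
\begin{enumerate}[\upshape(i)]
\item Let $B$ be a domain in $\CC^2$, and let $V$ be a component of $G^{-1}(B)$. If $F(Y)\cap V=\emptyset$, then $G(V)$ is dense in $B$.
\item Every hole of $G(X)$ is a hole of $G\circ F(Y)$.
\end{enumerate}
\end{theorem}

No assumption is made on the growth or the valence of the maps. The proof uses Cousin's problem and an auxiliary function, which is made to vanish to high order by counting dimensions and is then estimated by Schwarz's lemma. This last device is classical in transcendence theory, and it appears in Siegel's work \cite{Si55} on fields of meromorphic functions.

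Theorem~\ref{T:rigid} is false in dimension three, as we show in \S\ref{S:remarks}. We do not decide whether \eqref{E:DE} can hold when $p\ge3$.

\section{Proof of Theorem~\ref{T:main}}

In this section we deduce Theorem~\ref{T:main} from Theorem~\ref{T:rigid}, which is proved independently in the next section.

Recall that the non-regular points of a non-degenerate map form a proper analytic subset. Hence the regular points lying in a given domain form a dense subdomain, and the image of each non-empty open set has non-empty interior. It follows that a composition of maps between surfaces is non-degenerate if and only if each factor is.

There are two lemmas, one for non-degenerate maps and one for degenerate maps.

\begin{lemma}\label{L:nondeg}
For $n\ge1$, let $X_n$ be a Stein Liouville surface, and let $G_n:X_n\to\CC^2$ be a non-degenerate holomorphic map. Suppose that $G_{n+1}=G_n\circ\Phi_n$, where $\Phi_n:X_{n+1}\to X_n$ is holomorphic. Set
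\[
R_n:=G_n(X_n)\quad\text{and}\quad Z:=\bigcap_{n\ge1}\overline{R_n}.
\]
Then $Z$ is unbounded and has no isolated points, and $\bigcap_nR_n$ contains a dense $G_\delta$-subset of $Z$.
\end{lemma}

\begin{proof}
By Theorem~\ref{T:rigid}(ii), a hole of $R_n$ is a hole of $R_m$ for all $m\ge n$. Therefore any two holes of any two of the sets $R_n$ are equal or disjoint. These holes are open and their union is $\CC^2\setminus Z$. Consequently,
\begin{equation}\label{E:hole}
\begin{gathered}
\text{each domain disjoint from $Z$ lies in}\\
\text{a hole of $R_m$ for all large $m$.}
\end{gathered}
\end{equation}

If $Z$ were bounded (or empty), then \eqref{E:hole}, applied to the exterior of a ball, would show that some $G_m$ is bounded, and hence constant. If $z$ were an isolated point of $Z$, then \eqref{E:hole} would give a ball $B$ about $z$ and an index $m$ with $R_m\cap B=\{z\}$, so $G_m$ would be constant on a non-empty open set. Both conclusions contradict non-degeneracy.

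Let $O_n$ be the image under $G_n$ of its set of regular points. This is an open subset of $\CC^2$ contained in $R_n$. By Baire's theorem, it remains to show that $O_n\cap Z$ is dense in $Z$ for each $n$.

Suppose not. Then there are an index $n$ and an open ball $B$ such that $B\cap Z\ne\emptyset$ and $B\cap Z\cap O_n=\emptyset$. Note that $B$ meets every $R_m$. Let $V$ be a component of $G_n^{-1}(B)$, and let $V'$ be the set of regular points of $G_n$ in $V$. Then $G_n(V')$ is a domain contained in $B\cap O_n$, so it is disjoint from $Z$. By \eqref{E:hole}, it lies in a hole $U$ of $R_m$ for some $m>n$.

Put $F:=\Phi_n\circ\dots\circ\Phi_{m-1}$. As $G_n\circ F=G_m$ omits $U$, the map $F$ sends the open set $F^{-1}(V)$ into $V\setminus V'$, which has empty interior. Since $F$ is non-degenerate, it follows that $F^{-1}(V)=\emptyset$. By Theorem~\ref{T:rigid}(i), the set $G_n(V)$ is dense in $B$. Hence so is $G_n(V')$, and so is $U\cap B$. On the other hand, $R_m\cap B$ is the image of the non-empty open set $G_m^{-1}(B)$, so it has non-empty interior. Thus $R_m$ meets $U$, which is absurd.
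\end{proof}

\begin{lemma}\label{L:deg}
Let $G:\CC^2\to\CC^2$ be a degenerate entire map, and let $\Psi_1,\Psi_2,\dots$ be entire self-maps of $\CC^2$ such that no $G\circ\Psi_n$ is constant. Then $\bigcap_nG\circ\Psi_n(\CC^2)\ne\emptyset$.
\end{lemma}

\begin{proof}
We first check that the germ of $G$ at each point $x$ takes its values in an irreducible germ of a curve. As $G$ is non-constant, there is a complex line $\ell$ through $x$ on which it is non-constant. The image of the germ $(\ell,x)$ is an irreducible germ of a curve, say $\{P=0\}$. On a small ball $W$ about $x$, the function $P\circ G$ is holomorphic, and it vanishes on $\ell\cap W$. Choose $x'\in\ell\cap W$ at which the derivative of $G|_\ell$ is non-zero. Near $x'$, the map $G$ has constant rank one, so by the rank theorem it sends a neighbourhood of $x'$ into $G(\ell\cap W)$. Thus $P\circ G$ vanishes near $x'$, and hence on all of $W$.

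Now consider the set of all irreducible germs of curves at points of $\CC^2$. With local normalizations as charts, it is a disjoint union of Riemann surfaces, and the map $\pi$ taking each germ to its base point is holomorphic. (This is the classical construction of analytic configurations.) By the previous paragraph and the lifting property of normalizations, $G=\pi\circ\widehat G$, where $\widehat G$ is a holomorphic map of $\CC^2$ into one of these Riemann surfaces, say $\Sigma$.

A Riemann surface with three points removed is covered by the disk. So each of the non-constant maps $\widehat G\circ\Psi_n$ omits at most two points of $\Sigma$. Hence some $\sigma\in\Sigma$ lies in the range of all of them, and $\pi(\sigma)$ belongs to the required intersection.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:main}]
(i) Put $G_n:=F_1\circ\dots\circ F_n$. If all the $F_n$ are non-degenerate, then we apply Lemma~\ref{L:nondeg} with $X_n=\CC^2$. All the assertions follow, because a dense $G_\delta$-subset of a non-empty closed set without isolated points is uncountable.

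If some $G_n$ is constant, then the ranges are eventually equal to a single point, and \eqref{E:main} is clear. In the remaining case, some $G_k$ is degenerate and no $G_n$ is constant. Then \eqref{E:main} follows from Lemma~\ref{L:deg}, with $G:=G_k$ and $\Psi_n:=F_{k+1}\circ\dots\circ F_{k+n}$.

(ii) Pseudoconvex domains in $\CC^2$ are Stein, so Lemma~\ref{L:nondeg} applies, with $G_n$ and $\Phi_n$ the inclusion maps.
\end{proof}

\section{Proof of Theorem~\ref{T:rigid}}

We write $\hol(X)$ for the Fr\'echet space of holomorphic functions on $X$, and $\|h\|_K:=\sup_K|h|$. A family in $\hol(X)$ is called \emph{bounded} if it is uniformly bounded on each compact subset of $X$.

We prepare three lemmas. The first says that Cousin's problem can be solved for a bounded family all at once.

\begin{lemma}\label{L:cousin}
Let $X$ be a Stein manifold, not necessarily connected, which is the union of two open sets $U_0,U_1$. Let $(\phi_j)$ be a bounded family in $\hol(U_0\cap U_1)$. Then there are bounded families $(\alpha_j)$ in $\hol(U_0)$ and $(\beta_j)$ in $\hol(U_1)$ such that $\phi_j=\alpha_j-\beta_j$ on $U_0\cap U_1$.
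\end{lemma}

\begin{proof}
By Cartan's Theorem~B, the continuous linear map
\[
\hol(U_0)\times\hol(U_1)\to\hol(U_0\cap U_1),\qquad(\alpha,\beta)\mapsto\alpha-\beta,
\]
is surjective. Under a continuous linear surjection of Fr\'echet spaces, each compact set is the image of a compact set \cite[Corollary~26.22]{MV97}. By Montel's theorem, $(\phi_j)$ is contained in a compact set, and the result follows.
\end{proof}

Next, we prescribe principal parts along a hypersurface. What matters is that the exponential factor $2^a$ does not depend on the compact set on which the functions are measured.

\begin{lemma}\label{L:ML}
Let $f$ be a non-constant holomorphic function on a Stein surface $X$, and let $(w_b)$ be a bounded family in $\hol(\{|f|<1\})$. Then there are meromorphic functions $H_{ab}$ on $X$, defined for all integers $a\ge1$ and all $b$, such that
\begin{itemize}
\item $\bigl(2^{-a}H_{ab}\bigr)_{a,b}$ is a bounded family in $\hol(\{|f|>1/2\})$;
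\item $\bigl(2^{-a}(H_{ab}-w_b/f^a)\bigr)_{a,b}$ is a bounded family in $\hol(\{|f|<1\})$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $U_0:=\{|f|<1\}$ and $U_1:=\{|f|>1/2\}$. The functions $w_b/(2f)^a$ form a bounded family in $\hol(U_0\cap U_1)$. Write them as $\alpha_{ab}-\beta_{ab}$, as in Lemma~\ref{L:cousin}. Then define $H_{ab}$ to be $w_b/f^a-2^a\alpha_{ab}$ on $U_0$ and $-2^a\beta_{ab}$ on $U_1$.
\end{proof}

The Liouville property enters through the third lemma. In $\CC^2$, it is a consequence of Hadamard's three-circles theorem.

\begin{lemma}\label{L:three}
Let $X$ be a Liouville manifold, let $K_0,K_1$ be compact subsets of $X$ such that $K_0$ has non-empty interior, and let $0<\theta<1$. Then there is a compact set $K_2\subset X$ such that
\begin{equation}\label{E:three}
\|h\|_{K_1}\le\|h\|_{K_0}^{\theta}\,\|h\|_{K_2}^{1-\theta}\quad(h\in\hol(X)).
\end{equation}
\end{lemma}

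\begin{proof}
Let $(L_j)$ be an exhaustion of $X$ by compact sets containing $K_0\cup K_1$. Suppose that, for each $j$, some function $h_j$ violates \eqref{E:three} with $K_2=L_j$. As $h_j\not\equiv0$, we may assume that $\|h_j\|_{K_0}=1$, and then necessarily $\|h_j\|_{L_j}>1$. The functions
\[
u_j:=\frac{\log^+|h_j|}{\log\|h_j\|_{L_j}}
\]
are plurisubharmonic on $X$. They satisfy $u_j=0$ on $K_0$ and $u_j\le1$ on $L_j$, while $\sup_{K_1}u_j>1-\theta$. The upper semicontinuous regularization of $\limsup_ju_j$ is plurisubharmonic, is at most $1$, and vanishes on the interior of $K_0$. As $X$ is Liouville, it vanishes identically. By Hartogs' lemma, $\sup_{K_1}u_j\to0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:rigid}]
(i) Assume that $F(Y)\cap V=\emptyset$ and that $G(V)$ is not dense in $B$. We shall construct holomorphic functions on $X$ that violate Lemma~\ref{L:three}.

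\smallskip
\emph{Step 1: normalization.}
As $B$ is connected, it contains a boundary point $q$ of $\overline{G(V)}$. Choose a point $z_0\in B\setminus\overline{G(V)}$ and a regular point $x_0\in V$ of $G$, with $z_0$ and $G(x_0)$ so close to $q$ that $B$ contains the ball with centre $z_0$ and radius $9|G(x_0)-z_0|$. After a translation, a unitary map and a dilation of $\CC^2$, we have
\[
z_0=0,\qquad G(x_0)=(0,1),\qquad B\supset\{|z_1|<1,\ |z_2|<8\}.
\]
There is $\delta\in(0,1)$ such that $G(V)$ omits $\{|z_1|<\delta,\ |z_2|<\delta\}$. We replace the coordinate $z_1$ by $z_1/\delta$, which preserves the displayed properties. Write $G=(f,g)$, and set
\[
T:=\{x\in X:|f(x)|<1\},\qquad S:=\{x\in V\cap T:|g(x)|<8\}.
\]
Then $x_0\in S$, and $|g|\ge\delta$ on $S$. Also, since $V$ is a component of $G^{-1}(B)$, the set $S$ is open and closed in $T\cap\{|g|<8\}$. Put $\Lambda:=4/\delta$.

\smallskip
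\emph{Step 2: functions on $T$ that are large only on $S$.}
The set $\{x\in S:|g(x)|\le4\}$ is closed in $T$. Let $T'$ be its complement in $T$. The Stein manifold $T$ is the union of $S$ and $T'$, and $|4/g|<1$ on $S\cap T'$. By Lemma~\ref{L:cousin}, there are bounded families $(\alpha_b)$ in $\hol(S)$ and $(\beta_b)$ in $\hol(T')$ such that $(4/g)^b=\alpha_b-\beta_b$ on $S\cap T'$ for all integers $b\ge1$. Define $w_b\in\hol(T)$ to be $(4/g)^b-\alpha_b$ on $S$ and $-\beta_b$ on $T'$. Then
\begin{enumerate}[(a)]
\item $(\Lambda^{-b}w_b)$ is bounded in $\hol(T)$;
\item $(w_b-(4/g)^b)$ is bounded in $\hol(S)$;
\item $(w_b\circ F)$ is bounded in $\hol(F^{-1}(T))$.
\end{enumerate}
Property (c) holds because $F$ omits $V$, and so maps $F^{-1}(T)$ into $T'$.

\smallskip
\emph{Step 3: two solutions with the same principal parts.}
Apply Lemma~\ref{L:ML} on $X$ to the family in (a), and multiply the result by $\Lambda^b$. This gives meromorphic functions $H_{ab}$ on $X$ such that, with $r_{ab}:=H_{ab}-w_b/f^a$,
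\begin{equation}\label{E:Hbound}
\begin{aligned}
&(2^{-a}\Lambda^{-b}H_{ab})\ \text{is bounded in }\hol(\{|f|>1/2\}),\\
&(2^{-a}\Lambda^{-b}r_{ab})\ \text{is bounded in }\hol(\{|f|<1\}).
\end{aligned}
\end{equation}
Next, apply Lemma~\ref{L:ML} on $Y$ to the non-constant function $\tilde f:=f\circ F$ and the family in (c). This gives meromorphic functions $\tilde H_{ab}$ on $Y$ such that, with $\tilde r_{ab}:=\tilde H_{ab}-(w_b\circ F)/\tilde f^a$,
\begin{equation}\label{E:Htbound}
\begin{aligned}
&(2^{-a}\tilde H_{ab})\ \text{is bounded in }\hol(\{|\tilde f|>1/2\}),\\
&(2^{-a}\tilde r_{ab})\ \text{is bounded in }\hol(\{|\tilde f|<1\}).
\end{aligned}
\end{equation}
The difference $h_{ab}:=H_{ab}\circ F-\tilde H_{ab}$ equals $r_{ab}\circ F-\tilde r_{ab}$ on $\{|\tilde f|<1\}$. It is therefore holomorphic on the whole of $Y$, and
\begin{equation}\label{E:hbound}
(2^{-a}\Lambda^{-b}h_{ab})\ \text{is bounded in }\hol(Y).
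\end{equation}

\smallskip
\emph{Step 4: the auxiliary functions.}
Fix a closed coordinate ball $L\subset Y$, with centre $y_0$. Given a sequence of functions $\phi=(\phi_m)$ and a compact set $K$, we write
\[
\nu_K(\phi):=\limsup_{m\to\infty}\frac1m\log\|\phi_m\|_K.
\]

Let $N$ be a positive integer. For each $m\ge2$, consider the $m^2$ pairs $(a,b)$ with
\[
1\le a\le m\quad\text{and}\quad Nm\le b<(N+1)m.
\]
Unless otherwise indicated, sums below are over these pairs. As $Y$ has dimension two, vanishing to order at least $m$ at $y_0$ amounts to $m(m+1)/2<m^2$ linear conditions. So there are complex numbers $\lambda_{ab}$, depending on $m$ and $N$, such that $\max|\lambda_{ab}|=1$ and such that
\[
h_m:=\sum\lambda_{ab}h_{ab}
\]
vanishes to order at least $m$ at $y_0$. We claim that
\begin{equation}\label{E:tiny}
\nu_L(h)=-\infty.
\end{equation}
Indeed, put $A:=\log2+(N+1)\log\Lambda$. By \eqref{E:hbound}, we have $\nu_{L'}(h)\le A$ for \emph{every} compact set $L'\subset Y$. For $0<\epsilon<1$, let $L_\epsilon$ be the ball obtained by shrinking $L$ about $y_0$ by the factor $\epsilon$. By Schwarz's lemma, $\nu_{L_\epsilon}(h)\le A+\log\epsilon$. Lemma~\ref{L:three}, applied on $Y$ to the sets $L_\epsilon$ and $L$ with $\theta=1/2$, now gives $\nu_L(h)\le A+\frac12\log\epsilon$. Letting $\epsilon\to0$, we obtain \eqref{E:tiny}.

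Using the same coefficients, define
\[
E_m:=f^m\sum\lambda_{ab}H_{ab}\quad\text{and}\quad\tilde E_m:=\tilde f^m\sum\lambda_{ab}\tilde H_{ab}.
\]
As $a\le m$, these functions are holomorphic on $X$ and $Y$ respectively. On $T$, we have
\begin{equation}\label{E:expand}
E_m=\sum\lambda_{ab}f^{m-a}w_b+f^m\sum\lambda_{ab}r_{ab}.
\end{equation}

\smallskip
\emph{Step 5: upper bounds.}
For a compact set $K\subset X$, put $c(K):=\log2+\log^+\|f\|_K$. We estimate $E_m$ on $K\cap\{|f|\ge3/4\}$ by the first line of \eqref{E:Hbound}. On $K\cap\{|f|\le3/4\}$, we use \eqref{E:expand} together with (a) and the second line of \eqref{E:Hbound}. The result is
\begin{equation}\label{E:upper}
\nu_K(E)\le c(K)+(N+1)\log\Lambda.
\end{equation}

Let $K_0:=F(L)$. This is a compact set, and it has non-empty interior because $F$ is non-degenerate. The same estimate on $Y$, using (c) and \eqref{E:Htbound}, involves no factor $\Lambda^b$, and gives $\nu_L(\tilde E)\le c(K_0)$. Since $E_m\circ F=\tilde E_m+\tilde f^mh_m$, it follows from \eqref{E:tiny} that
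\begin{equation}\label{E:small}
\nu_{K_0}(E)\le c(K_0).
\end{equation}

\smallskip
\emph{Step 6: a lower bound.}
As $x_0$ is a regular point of $G$, the functions $s:=f$ and $t:=4/g$ are local coordinates near $x_0$, in which $x_0=(0,4)$. Fix $\eta\in(0,1)$ so small that the coordinate bidisk
\[
K_1:=\{|s|\le\eta,\ |t-4|\le\eta\}
\]
is a compact subset of $S$. By \eqref{E:expand} and (b), near $K_1$ we have
\[
E_m-e_m=\sum\lambda_{ab}s^{m-a}t^b+s^m\sum\lambda_{ab}r_{ab},
\]
where $e_m:=\sum\lambda_{ab}s^{m-a}(w_b-t^b)$ satisfies $\|e_m\|_{K_1}\le Cm^2$, with $C$ independent of $m$.

Choose $a$ such that $\max_b|\lambda_{ab}|=1$. In the expansion of $E_m-e_m$ in powers of $s$, the coefficient of $s^{m-a}$ is $\sum_b\lambda_{ab}t^b=t^{Nm}Q(t)$, where $Q$ is a polynomial of degree less than $m$ with a coefficient of modulus one. Since $|t|\ge3$ on $K_1$, Cauchy's estimate gives
\[
3^{Nm}\max_{|t-4|\le\eta}|Q(t)|\le\eta^{-m}\bigl(\|E_m\|_{K_1}+Cm^2\bigr).
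\]
On the other hand, by Cauchy's estimate and the standard bound for the growth of a polynomial outside a disk,
\[
1\le\max_{|t|=1}|Q(t)|\le\max_{|t-4|\le5}|Q(t)|\le(5/\eta)^m\max_{|t-4|\le\eta}|Q(t)|.
\]
Hence $\|E_m\|_{K_1}+Cm^2\ge(3^N\eta^2/5)^m$. Provided that $3^N\eta^2>5$, we conclude that
\begin{equation}\label{E:lower}
\nu_{K_1}(E)\ge N\log3+\log(\eta^2/5).
\end{equation}

\smallskip
\emph{Step 7: conclusion.}
Choose $\theta\in(0,1)$ such that $(1-\theta)\log\Lambda<\log3$, and let $K_2\subset X$ be the compact set given by Lemma~\ref{L:three} for $K_0,K_1$ and $\theta$. None of $\Lambda,\eta,\theta,K_0,K_1,K_2$ depends on $N$. We apply \eqref{E:three} to the functions $E_m$, and insert the bounds \eqref{E:upper}, \eqref{E:small} and \eqref{E:lower}. For all large $N$, this yields
\[
N\log3+\log(\eta^2/5)\le\theta c(K_0)+(1-\theta)\bigl(c(K_2)+(N+1)\log\Lambda\bigr).
\]
Dividing by $N$ and letting $N\to\infty$, we get $\log3\le(1-\theta)\log\Lambda$, contrary to the choice of $\theta$. This proves (i).

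\smallskip
(ii) Let $U$ be a hole of $G(X)$. It is contained in a hole $B$ of $G\circ F(Y)$. Suppose that $G^{-1}(B)$ is non-empty, and let $V$ be one of its components. Then $F(Y)\cap V=\emptyset$, so $G(V)$ is dense in $B$ by (i). This is impossible, since $G$ omits $U$. Thus the domain $B$ is disjoint from $G(X)$, hence from its closure, and so $B=U$.
\end{proof}

\section{Concluding remarks}\label{S:remarks}

Both hypotheses in Theorem~\ref{T:main}(ii) are needed. The domains $\{|z_1|>n\}$ are pseudoconvex, and the domains $\{|z|>n\}$ are Liouville (they are even Oka manifolds, by a theorem of Kusakabe \cite{Ku24}). Each of these sequences has empty intersection. Also, the intersection in \eqref{E:main} need not have interior points: one can choose injective maps $F_n$ successively so that $F_1\circ\dots\circ F_n$ omits the $n$th point of a countable dense set.

The dimension was used in the count in Step~4, and Theorem~\ref{T:rigid} does fail in $\CC^3$. To see this, consider the automorphism
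\[
(z_1,z_2,z_3)\mapsto(z_2,\ z_3,\ z_2^2+z_1/2).
\]
It has an attracting fixed point at the origin. By \cite[Appendix]{RR88}, the basin of such a point is the range of an injective entire map $F:\CC^3\to\CC^3$. The closed set
\[
\bigl\{z\in\CC^3:\max(|z_2|,|z_3|)\ge\max(|z_1|,2)\bigr\}
\]
is forward invariant and does not contain the origin, so $F$ omits it. Let $\Phi$ be a biholomorphism of $\CC^2$ onto a Fatou--Bieberbach domain $D$ having a hole $U$, and put $G(z):=(z_1,\Phi(z_2,z_3))$. Then $\CC\times U$ is a hole of $G(\CC^3)=\CC\times D$. However, the part of $G\circ F(\CC^3)$ where $|z_1|<2$ lies in $\CC\times K$, where $K:=\Phi(\{|z_2|\le2,\ |z_3|\le2\})$ is a compact subset of $D$. So $\{0\}\times\partial U$ is disjoint from the closure of $G\circ F(\CC^3)$, and the hole has been enlarged.

Thus, for $p\ge3$, a hole can be enlarged at least once. We do not know whether this can be repeated indefinitely, and the question of Dixon and Esterle remains open in those dimensions.

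\begin{thebibliography}{99}

\bibitem{DE86}
P.~G. Dixon and J.~Esterle,
Michael's problem and the Poincar\'e--Fatou--Bieberbach phenomenon,
\emph{Bull. Amer. Math. Soc. (N.S.)} 15 (1986), 127--187.

\bibitem{Es96}
J.~Esterle,
Picard's theorem, Mittag-Leffler methods, and continuity of characters on Fr\'echet algebras,
\emph{Ann. Sci. \'Ecole Norm. Sup. (4)} 29 (1996), 539--582.

\bibitem{Es12}
J.~Esterle,
Kaplansky's and Michael's problems: a survey,
\emph{Ann. Funct. Anal.} 3 (2012), no.~2, 66--88.

\bibitem{FK21}
F.~Forstneri\v c and F.~Kutzschebauch,
The first thirty years of Anders\'en--Lempert theory,
arXiv:2111.08802.

\bibitem{Ku24}
Y.~Kusakabe,
Oka properties of complements of holomorphically convex sets,
\emph{Ann. of Math. (2)} 199 (2024), 899--917.

\bibitem{MV97}
R.~Meise and D.~Vogt,
\emph{Introduction to Functional Analysis},
Oxford University Press, 1997.

\bibitem{Mi52}
E.~A. Michael,
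Locally multiplicatively-convex topological algebras,
\emph{Mem. Amer. Math. Soc.} 11 (1952).

\bibitem{Pa26}
S.~R. Patel,
On an affirmative solution to Michael's problem, with applications to automatic continuity theory,
arXiv:2610.39260.

\bibitem{RR88}
J.-P. Rosay and W.~Rudin,
Holomorphic maps from $\CC^n$ to $\CC^n$,
\emph{Trans. Amer. Math. Soc.} 310 (1988), 47--86.

\bibitem{Si55}
C.~L. Siegel,
Meromorphe Funktionen auf kompakten analytischen Mannigfaltigkeiten,
\emph{Nachr. Akad. Wiss. G\"ottingen Math.-Phys. Kl. IIa} (1955), 71--77.

\bibitem{Wo05}
E.~F. Wold,
Fatou--Bieberbach domains,
\emph{Internat. J. Math.} 16 (2005), 1119--1130.

\end{thebibliography}

\end{document}
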